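\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\Vect}{\mathcal{V}ec}
\newcommand{\sVect}{s\mathcal{V}ec}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\ov}{\overline}
\newcommand{\inv}[1]{\langle #1\rangle}
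\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\coev}{coev}

\begin{document}

\title{Turaev--Viro invariants determine the Drinfeld center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Turaev--Viro invariants of a spherical fusion category $\C$ extend to a
3-2-1 TQFT, namely the Reshetikhin--Turaev theory of the Drinfeld center
$Z(\C)$. We prove the converse: in characteristic zero, a modular category
reproduces these invariants of closed 3-manifolds only if it is $Z(\C)$, up
to an explicit sign twist of the braiding. We deduce that two spherical
fusion categories have the same Turaev--Viro invariants if and only if they
are Morita equivalent. No unitarity is assumed.
\end{abstract}

\maketitle

\section*{Introduction}

The state sum of Turaev and Viro \cite{TV}, in the general form due to
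Barrett and Westbury \cite{BW}, produces from a spherical fusion category
$\C$ an invariant $Z_{TV,\C}(M)$ of closed oriented 3-manifolds. Balsam and
Kirillov \cite{BaK} showed that it is the top level of a 3-2-1 extended TQFT
whose value on the circle is the Drinfeld center $Z(\C)$. The comparison with
the Reshetikhin--Turaev invariant,
$$
Z_{TV,\C}(M)=Z_{RT,Z(\C)}(M),
$$
still a conjecture in that paper, was proved by Turaev and Virelizier
\cite{TVi} and by Balsam \cite{Ba}. It has since been carried over to
non-semisimple categories, in \cite{MSWY} for modular functors and in
\cite{BCG} for invariants of 3-manifolds.

All these results go from the category to the invariants. They do not say
whether the numbers $Z_{TV,\C}(M)$ force the value on the circle to be
$Z(\C)$ or, more generally, whether a modular category can be recovered from
its invariants. Small sets of invariants are known to be insufficient.
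Mignard and Schauenburg \cite{MS} found inequivalent centers with the same
modular data. Luo and Tian \cite{LT}, answering a question of \cite{BDG},
found inequivalent centers with the same invariants of all colored links
with at most two components. On the positive side, closed manifolds separate
some particular families: large classes of Tambara--Yamagami categories
\cite{TVa,BJ}, the smallest examples of \cite{MS} (see \cite{WW}), and the
examples of \cite{LT}. The closest general result known to us is that of
McNamara and Wang \cite{MW}, who use reflection positivity to reconstruct a
unitary field theory from its partition functions on closed manifolds.

The present paper recovers the category itself, for all spherical fusion and
modular categories over an algebraically closed field of characteristic zero.
We show that for a modular category $\B$, with the appropriate normalization
of $Z_{RT}$,
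$$
Z_{TV,\C}=Z_{RT,\B}\quad\Longleftrightarrow\quad
\B\simeq Z(\C)^\eps\ \text{ for some }\eps .
$$
Here $\eps$ is a $\Z_2$-grading of $Z(\C)$, and $Z(\C)^\eps$ is obtained by
changing the sign of the braiding of two odd objects. Thus the extension to
the circle is unique up to these signs, and the signs do occur. When two
state sums are compared, the ambiguity disappears:
$$
Z_{TV,\C}=Z_{TV,\C'}\quad\Longleftrightarrow\quad
\C\text{ and }\C'\text{ are Morita equivalent}.
$$
Both statements follow from Theorem~\ref{t:RT}, which describes when two
arbitrary modular categories have the same invariants. It is enough to
compare the invariants of hyperbolic rational homology spheres. In
Section~\ref{s:examples} we show that the result fails in positive
characteristic, for integral homology spheres, and for manifolds of any
bounded Heegaard genus. Non-semisimple categories are not considered here.

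The proof has two steps. We first recover the invariants of colored links
from those of closed manifolds, adapting an interpolation argument used by
Lov\'asz \cite{Lo} for graph homomorphisms. We then show that the invariants
of colored links determine a modular category (Theorem~\ref{t:links}). For
this we use the observation of \cite{DHW,HT} that gauge orbits of structure
constants are closed, so that invariant polynomials separate them; a similar
argument for Hopf algebras appears in \cite{DKS}. The new point is that in a
modular category all these polynomials are computed by links.

\section{Preliminaries I: modular categories}\label{s:prelim}

We begin with the notation and the known results on which we rely. General
references are \cite{EGNO,BK,Tu}.

The ground field $\kk$ is algebraically closed and, except in
Example~\ref{x:charp}, of characteristic zero. Unless stated otherwise,
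3-manifolds are closed, connected and oriented. A \emph{link} is a framed
oriented link in $S^3$, possibly empty.

Let $\B$ be a modular category, i.e.\ a ribbon fusion category with
invertible $S$-matrix; we suppress its associativity constraints. Its simple
objects are $X_i$, $i\in I$, with $X_0=\one$ and $X_i^*\simeq X_{i^*}$. We
write $c$ for the braiding, $d_i\ne0$ for the dimensions, $\theta_i$ for the
twists and $N_{ij}^k$ for the fusion coefficients. By Vafa's theorem the
$\theta_i$ are roots of unity. We regard a square root $\DD$ of
$\sum_i d_i^2$ as part of the data of $\B$, and put
$$
\xi=\DD^{-1}\sum_i\theta_id_i^2 .
$$
Both $\DD$ and $\xi$ are non-zero.

For a link $L$ with $m$ components and a coloring $\la\in I^m$, let
$\inv{L,\la}\in\kk$ be the Reshetikhin--Turaev invariant. It is
multiplicative under split union, and the unknot with framing $n$ has value
$\theta_i^nd_i$. Let $s_{ij}$ be the value of the Hopf link, and
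$\bar s_{ij}=s_{i^*j}$ its value after one component is reversed. We have
the orthogonality relation and the Verlinde formula
\cite[Section 3.1]{BK}:
\begin{equation}\label{e:verlinde}
\sum_k s_{ik}\bar s_{jk}=\DD^2\delta_{ij},\qquad
N_{ij}^k=\frac1{\DD^2}\sum_l\frac{s_{il}s_{jl}\bar s_{kl}}{d_l}.
\end{equation}

A component may also be colored by the formal sum $\omega=\sum_i d_iX_i$.
The following ``killing property'' will be our main tool.

\begin{lemma}[{\cite[Section 3.1]{BK}}]\label{l:kill}
Consider parallel strands representing the identity of an object $V$.
Encircling them by a $0$-framed unknot colored by $\omega$ gives the morphism
$\DD^2P_V$, where $P_V$ is the projector onto the sum of all summands of $V$
isomorphic to $\one$.
\end{lemma}

Let $\{L\}$ be the value of $L$ with all components colored by $\omega$. If
$M_L$ is obtained by surgery on $L$ and $\sigma(L)$ is the signature of the
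linking matrix, then
\begin{equation}\label{e:RT}
Z_{RT,\B}(M_L)=\DD^{-m-1}\xi^{-\sigma(L)}\{L\}.
\end{equation}
When $\xi=1$, this invariant is part of a $(2+1)$-dimensional TQFT without
anomaly.

\begin{theorem}[\cite{Mu1,TVi,Ba}]\label{t:TVRT}
Let $\C$ be a spherical fusion category. Then $Z(\C)$ is modular, one can
take $\DD=\dim\C$, and with this choice $\xi=1$. The TQFTs $Z_{TV,\C}$ and
$Z_{RT,Z(\C)}$ are isomorphic.
\end{theorem}

We always use this choice of $\DD$ for a center. Recall also that two fusion
categories are Morita equivalent if and only if their centers are equivalent
as braided categories \cite[Theorem 3.1]{ENO2}, and that $\dim\C$ is a Morita
invariant \cite[Theorem 2.15]{ENO1}. Neither notion involves the spherical
structure.

\section{Preliminaries II: sign twists}\label{s:signs}

We now describe an operation that does not change the invariants of closed
manifolds. It is familiar as the passage between the Kauffman bracket and the
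representations of $U_q\mathfrak{sl}_2$.

\begin{definition}
A \emph{sign} on $\B$ is a function $\eps\colon I\to\{\pm1\}$ such that
$\eps_k=\eps_i\eps_j$ whenever $N_{ij}^k\neq0$. It defines a (possibly
trivial) $\Z_2$-grading, and we write $|X|\in\{0,1\}$ for the parity of a
homogeneous object. The \emph{sign twist} $\B^\eps$ is the tensor category
$\B$ with the same twist $\theta$, the same $\DD$, and the braiding
$$
c^\eps_{X,Y}=(-1)^{|X||Y|}c_{X,Y}.
$$
\end{definition}

Let $\sVect$ be the symmetric category of super vector spaces with the
identity twist, so that the odd line $\Pi$ has dimension $-1$. The functor
$X\mapsto X\boxtimes\Pi^{|X|}$ identifies $\B^\eps$ with a full ribbon
subcategory of $\B\boxtimes\sVect$.

\begin{lemma}\label{l:twist}
\par\noindent
\begin{enumerate}
\item The link invariants of $\B^\eps$ are
$\inv{L,\la}^\eps=\inv{L,\la}\prod_a\eps_{\la_a}$.
\item $\B^\eps$ is modular, and $Z_{RT,\B^\eps}(M)=Z_{RT,\B}(M)$ for all $M$.
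\item If $\xi=1$, the TQFTs $Z_{RT,\B^\eps}$ and $Z_{RT,\B}$ are isomorphic.
\end{enumerate}
\end{lemma}

\begin{proof}
The value of a ribbon graph in $\sVect$ depends neither on its embedding nor
on its framing. In particular, the value of a link is the product of the
dimensions of its colors, which gives (1). Hence $d_i^\eps=\eps_id_i$ and
$s^\eps_{ij}=\eps_i\eps_js_{ij}$. So $\B^\eps$ is modular with the same $\xi$,
and the two signs contributed by an $\omega$-colored component cancel. This
gives (2).

For (3), recall that the state space of a closed surface $\Sigma$ is spanned
by the vectors of pairs $(W,\Ga)$, where $\partial W=\Sigma$ and
$\Ga\subset W$ is a closed ribbon graph with edges colored by simple objects
\cite[Section IV.2]{Tu}. A linear combination of these vectors vanishes if and
only if it pairs to zero with all such vectors for $\ov\Sigma$.

For $\B^\eps$ we may take $\Ga$ to be a pair $(\Ga_1,\Ga_2)$ of colorings of
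one graph by $\B$ and by $\sVect$, in which the coupons of $\Ga_2$ are
isomorphisms between lines. Every $\Ga_1$ with non-zero coupons occurs in such
a pair, and the value $\inv{\Ga_2}$ is a non-zero scalar. The cancellation of
signs in the surgery formula gives, for closed $M$,
$$
Z_{RT,\B^\eps}(M,\Ga)=\inv{\Ga_2}\,Z_{RT,\B}(M,\Ga_1).
$$
So $(W,\Ga)\mapsto\inv{\Ga_2}(W,\Ga_1)$ preserves the pairings and induces an
isomorphism of state spaces. It commutes with attaching cobordisms and with
disjoint unions.
\end{proof}

Since $\B$ is modular, every sign is the double braiding with an invertible
object \cite[Theorem 6.3]{GN}. That is, there is an object $g$ with
$g\otimes g\simeq\one$ and $c_{X,g}c_{g,X}=(-1)^{|X|}\id$ for homogeneous $X$.
Define $q\in\kk$ by $c_{g,g}=q\,\id$. Then
\begin{equation}\label{e:g}
q^2=(-1)^{|g|},\qquad d_g=\pm1,\qquad \theta_g=q\,d_g,\qquad
\theta_{X_i\otimes g}=\eps_i\theta_i\theta_g .
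\end{equation}
The next lemma is a variant of the simple current construction; compare
\cite{EM}.

\begin{lemma}\label{l:Phi}
Suppose that $q=\pm1$. Then $\Phi(X)=X\otimes g^{|X|}$ is a parity-preserving
tensor autoequivalence of $\B$. It is a braided equivalence $\B\to\B$ if
$q=-1$, and a braided equivalence $\B^\eps\to\B$ if $q=1$.
\end{lemma}

\begin{proof}
By \eqref{e:g} the object $g$ is even, so $\Phi$ preserves parity and is an
equivalence of linear categories. Fix an isomorphism
$n\colon g\otimes g\to\one$. Naturality of the braiding gives
$n\otimes\id=(\id\otimes n)c_{g\otimes g,g}=q^2(\id\otimes n)=\id\otimes n$.
So $n$ defines associative isomorphisms
$n_{x,y}\colon g^x\otimes g^y\to g^{x+y}$ for $x,y\in\Z_2$. For objects $X,Y$
of parities $x,y$, put
$$
J_{X,Y}=(\id_{X\otimes Y}\otimes n_{x,y})
(\id_X\otimes c_{g^x,Y}\otimes\id_{g^y}).
$$
This is a tensor structure on $\Phi$, by the hexagon axioms and the
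associativity of $n_{x,y}$. Now expand $c_{\Phi X,\Phi Y}$ into four
crossings. In $J_{Y,X}\,c_{\Phi X,\Phi Y}$ the double braiding of $X$ with
$g^y$ contributes $(-1)^{xy}$, and the crossing of $g^x$ with $g^y$ contributes
$q^{xy}$. Therefore
$$
J_{Y,X}\,c_{\Phi X,\Phi Y}=(-q)^{xy}\,\Phi(c_{X,Y})\,J_{X,Y},
$$
which proves both claims.
\end{proof}

\begin{lemma}\label{l:witt}
If $\B$ and $\B^\eps$ are both braided equivalent to centers of fusion
categories, then $q=1$.
\end{lemma}

\begin{proof}
Let $\TT=Z(\Vect_{\Z_2})$. Its simple objects $\one,a,b,\psi$ are invertible,
with self-braidings $1,1,1,-1$. The double braiding of $\psi$ with $a$ and
with $b$ is $-1$, and $\psi$ generates a braided subcategory equivalent to
$\sVect$. So $X\mapsto X\boxtimes\psi^{|X|}$ is a full braided embedding of
$\B^\eps$ in $\B\boxtimes\TT$. A non-degenerate subcategory splits off
together with its centralizer \cite[Theorem 4.2]{Mu2}. Hence
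$$
\B\boxtimes\TT\simeq\B^\eps\boxtimes\PP,
$$
where the centralizer $\PP$ is non-degenerate, of Frobenius--Perron dimension
$4$. It contains the four distinct invertible objects $\one\boxtimes\one$,
$\one\boxtimes\psi$, $g\boxtimes a$, $g\boxtimes b$. So these are all its
simple objects, and their self-braidings are $1,-1,q,q$.

Non-degenerate braided fusion categories modulo centers form a group, the Witt
group, and a category has trivial class if and only if it is a center
\cite[Section 5.1 and Proposition 5.8]{DMNO}. Thus $\PP\simeq Z(\mathcal A)$
for a fusion category $\mathcal A$ of Frobenius--Perron dimension $2$. Such a
category has exactly two simple objects, both invertible, so it is faithfully
$\Z_2$-graded. Its unit object, with the half-braiding given by the sign of
this grading, is a non-trivial invertible object of $Z(\mathcal A)$ with
self-braiding $1$. Hence $q=1$.
\end{proof}

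\section{Categories with the same invariants}\label{s:main}

We can now state the main results. The two theorems are proved in
Section~\ref{s:proof}.

\begin{theorem}\label{t:RT}
For modular categories $\B,\B'$, the following are equivalent.
\begin{enumerate}
\item $Z_{RT,\B}(M)=Z_{RT,\B'}(M)$ for all closed oriented 3-manifolds $M$.
\item The same holds for all hyperbolic rational homology spheres $M$.
\item $\DD=\DD'$, and $\B'$ is ribbon equivalent to a sign twist of $\B$.
\end{enumerate}
\end{theorem}

A non-trivial sign twist changes the sign of some $d_i$. So if $\kk=\CC$ and
all dimensions in $\B$ and $\B'$ are positive, as in the unitary case, then
(3) says that $\DD=\DD'$ and $\B\simeq\B'$.

\begin{theorem}\label{t:TV}
Let $\C$ be a spherical fusion category.
\begin{enumerate}
\item A modular category $\B$ satisfies $Z_{RT,\B}(M)=Z_{TV,\C}(M)$ for all $M$
if and only if $\DD=\dim\C$ and $\B$ is ribbon equivalent to a sign twist of
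$Z(\C)$.
\item For a spherical fusion category $\C'$, the following are equivalent.
\begin{enumerate}
\item The $(2+1)$-dimensional TQFTs $Z_{TV,\C}$ and $Z_{TV,\C'}$ are
isomorphic.
\item $Z_{TV,\C}(M)=Z_{TV,\C'}(M)$ for all closed oriented 3-manifolds $M$.
\item The same holds for all hyperbolic rational homology spheres $M$.
\item The fusion categories $\C$ and $\C'$ are Morita equivalent.
\end{enumerate}
\end{enumerate}
\end{theorem}

By a 3-2-1 TQFT we mean a symmetric monoidal functor from the oriented bordism
bicategory to Cauchy complete linear categories.

\begin{corollary}\label{c:ext}
The 3-2-1 TQFTs whose invariants of closed 3-manifolds are $Z_{TV,\C}$ are, up
to equivalence, exactly the extended Reshetikhin--Turaev theories of the sign
twists of $Z(\C)$. In particular, each of them assigns to the circle the
tensor category $Z(\C)$.
\end{corollary}

\begin{proof}
We use the classification of \cite{BDSV}, in the form proved in
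\cite[Section 1.2]{Lim}: the 3-2-1 TQFTs are the finite direct sums of extended
Reshetikhin--Turaev theories of modular categories with $\xi=1$. The number of
summands is the value on $S^2\times S^1$, which is $1$ for $Z_{TV,\C}$. Now
apply Theorem~\ref{t:TV}(1).
\end{proof}

\section{From closed manifolds to colored links}\label{s:colors}

In this section $\B$ and $\B'$ satisfy condition (2) of Theorem~\ref{t:RT}, and
primes refer to $\B'$. Our goal is the following statement.

\begin{theorem}\label{t:colors}
We have $\DD=\DD'$, and there are a sign $\eps$ on $\B$ and a bijection
$\pi\colon I\to I'$ such that $\inv{L,\la}^\eps=\inv{L,\pi\la}'$ for all links
$L$ and all colorings $\la$.
\end{theorem}

\subsection*{Uncolored links}
We first remove the restriction on the manifolds. Surgeries that preserve
quantum invariants up to a phase, as used here, are studied in \cite{Gi}.

\begin{lemma}\label{l:uncolored}
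We have $\DD=\DD'$, and $\{L\}=\{L\}'$ for every link $L$.
\end{lemma}

\begin{proof}
Choose $N\ge1$ such that all twists in both categories are $N$-th roots of
unity, and let $L$ have $m\ge0$ components. By Myers' theorem
\cite[Theorem 1.1]{My}, the exterior of $L$ contains a null-homotopic knot $K$
whose exterior in it is irreducible, boundary-irreducible, atoroidal and
anannular. By Thurston's hyperbolization theorem \cite{Th},
$S^3\setminus(L\cup K)$ is hyperbolic of finite volume.

For an integer $t\ge0$, form a link $L_t$ as follows. Raise the framing $n_a$
of each component of $L$ to $n_a+Nt$, add $K$ with framing $0$, and add a small
meridian of $K$ with framing $Nt$. For $t>0$, the manifold $M_{L_t}$ is the Dehn
filling of the exterior of $L\cup K$ with slopes $n_a+Nt$ and $-1/(Nt)$. After
excluding finitely many slopes on each cusp, all fillings are hyperbolic
\cite{Th}. So $M_{L_t}$ is hyperbolic for large $t$.

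The linking matrix of $L_t$ is the direct sum of
$\mathrm{lk}(L)+Nt\cdot\mathrm{Id}$ and
$\left(\begin{smallmatrix}0&\pm1\\ \pm1&Nt\end{smallmatrix}\right)$. For large $t$
it is non-degenerate of signature $m$, so $M_{L_t}$ is a rational homology
sphere.

By the choice of $N$ we have $\{L_t\}=\{L_0\}$. By Lemma~\ref{l:kill}, the
meridian in $L_0$ forces the color of $K$ to be trivial, so
$\{L_0\}=\DD^2\{L\}$. The same holds for $\B'$. Now \eqref{e:RT} and the
hypothesis give
$$
\DD^{-m-1}\xi^{-m}\{L\}=(\DD')^{-m-1}(\xi')^{-m}\{L\}'.
$$
The empty link gives $\DD=\DD'$. The $0$-framed unknot, for which
$\{L\}=\DD^2$, then gives $\xi=\xi'$. The lemma follows.
\end{proof}

\subsection*{Components with equal colors}
It is convenient to renormalize. Put
$$
u(L,\la)=\frac{\inv{L,\la}}{\prod_a d_{\la_a}},\qquad
\mu_i=\frac{d_i^2}{\DD^2},
$$
so that $\sum_i\mu_i=1$. For a finite set $V$ and $x\in I^V$, write
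$\mu_x=\prod_{v\in V}\mu_{x_v}$.

A \emph{pattern} $(L,V,f)$ consists of a link $L$, a finite set $V$ of
variables, and a map $f$ from the set of components of $L$ to $V$. Every
$x\in I^V$ gives a coloring $x\circ f$ of $L$. Define
$$
E(L,V,f)=\sum_{x\in I^V}\mu_x\,u(L,x\circ f).
$$

\begin{lemma}\label{l:pattern}
$E(L,V,f)=E'(L,V,f)$ for every pattern.
\end{lemma}

\begin{proof}
Since $\sum_i\mu_i=1$, we may discard unused variables and assume that $f$ is
surjective. We use induction on $m-|V|$, where $m$ is the number of components.
If $m=|V|$, then $E=\DD^{-2m}\{L\}$ and Lemma~\ref{l:uncolored} applies.

Otherwise two distinct components $K_1,K_2$ carry the same variable. After an
isotopy, some ball meets $L$ in a cap of $K_1$ and a cup of $K_2$, so that when
both have color $i$ this tangle represents
$$
\coev_{X_i}\circ\,\widetilde\ev_{X_i}=d_i\,P_{X_i\otimes X_i^*}.
$$
Replace the tangle by two antiparallel vertical strands encircled by a
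$0$-framed unknot. In the resulting link $L^\flat$, the components $K_1,K_2$ are
merged into one, which keeps their variable. The unknot receives a new variable.

Suppress the colors of the remaining components. By Lemma~\ref{l:kill},
$$
\sum_kd_k\inv{L^\flat,(i,k)}=\frac{\DD^2}{d_i}\inv{L,(i,i)},
\qquad\text{that is,}\qquad
\sum_k\mu_k\,u(L^\flat,(i,k))=u(L,(i,i)).
$$
So the new pattern has the same value of $E$, and likewise of $E'$. It has $m$
components and one more variable, which completes the induction.
\end{proof}

\subsection*{Separating the colors}

\begin{proof}[Proof of Theorem~\ref{t:colors}]
Let $r=\max(|I|,|I'|)$ and $\Omega=I^r\sqcup(I')^r$. A pattern with set of
variables $\{1,\dots,r\}\sqcup V$ defines a function $\phi$ on $\Omega$ by
$$
\phi(x)=\sum_{y\in I^V}\mu_y\,u\bigl(L,(x,y)\circ f\bigr),\qquad x\in I^r,
$$
and by the same formula with primes on $(I')^r$. Let $A$ be the linear span of
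these functions. It is a unital algebra: the empty link gives the constant
function, and products come from split unions with disjoint sets $V$. By
Lemma~\ref{l:pattern},
\begin{equation}\label{e:moments}
\sum_{x\in I^r}\mu_x\phi(x)=\sum_{x\in (I')^r}\mu'_x\phi(x)
\qquad\text{for all }\phi\in A.
\end{equation}
For $1\le a,b\le r$, apply the construction to a split union of two Hopf links,
one with a reversed component. By \eqref{e:verlinde}, $A$ contains the function
$$
\Delta_{ab}(x)=\sum_k\mu_k\,\frac{s_{x_ak}}{d_{x_a}d_k}\,
\frac{\bar s_{x_bk}}{d_{x_b}d_k}=\frac{\delta_{x_a,x_b}}{d_{x_a}^2},
$$
given by the same formula with primes on $(I')^r$.

Choose a point $x\in\Omega$ with $r$ distinct entries. Let $Q\subset\Omega$ be
the set of points at which every function in $A$ takes the same value as at $x$.
For each $z\notin Q$, the algebra $A$ contains a function equal to $1$ at $x$ and
to $0$ at $z$. The product of these functions is the indicator of $Q$, which
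therefore lies in $A$.

Because of the functions $\Delta_{aa}$ and the equality $\DD=\DD'$, all points of
$Q$ have the same non-zero weight in \eqref{e:moments}. As $\kk$ has
characteristic zero, we obtain $|Q\cap I^r|=|Q\cap(I')^r|$. So $Q$ contains a
point $z\in I^r$ and a point $z'\in(I')^r$. Because of the functions
$\Delta_{ab}$, each of them has $r$ distinct entries. Hence $|I|=|I'|=r$, and
$\pi(z_a)=z'_a$ defines a bijection. The functions $\Delta_{aa}$ and the patterns
with $V=\varnothing$ show that
$$
(d'_{\pi i})^2=d_i^2,\qquad u'(L,\pi\la)=u(L,\la)
$$
for all $i$, $L$ and $\la$. Putting $\eps_i=d'_{\pi i}/d_i=\pm1$, we get
$$
\inv{L,\pi\la}'=\inv{L,\la}\prod_a\eps_{\la_a}.
$$
The Verlinde formula now gives
$(N')_{\pi i,\pi j}^{\pi k}=\eps_i\eps_j\eps_kN_{ij}^k$. Fusion coefficients are
non-negative integers, so $\eps_i\eps_j\eps_k=1$ whenever $N_{ij}^k\neq0$. Thus
$\eps$ is a sign, and Lemma~\ref{l:twist}(1) finishes the proof.
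\end{proof}

\section{From colored links to modular categories}\label{s:links}

The second step is independent of the first.

\begin{theorem}\label{t:links}
Let $\B,\B'$ be modular categories, and let $\pi\colon I\to I'$ be a bijection
such that $\inv{L,\la}=\inv{L,\pi\la}'$ for all links $L$ and all colorings
$\la$. Then $\pi$ is induced by a ribbon equivalence $\B\to\B'$.
\end{theorem}

We identify $I'$ with $I$ by means of $\pi$. Unknots and Hopf links show that the
two categories have the same $d_i$, $\theta_i$, $s_{ij}$, $\bar s_{ij}$ and
$\DD^2$. By \eqref{e:verlinde} they have the same fusion coefficients, hence the
same unit and the same involution $i\mapsto i^*$.

\subsection*{The variety of structure constants}
Fix vector spaces $H_{ij}^k$ of dimension $N_{ij}^k$, and let
$G=\prod_{i,j,k}GL(H_{ij}^k)$. Let $W$ be the vector space of collections
$(F,\bar F,R,\bar R)$, where
$$
F_{ijk}^l\colon\bigoplus_mH_{ij}^m\otimes H_{mk}^l\to
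\bigoplus_nH_{jk}^n\otimes H_{in}^l,\qquad
R_{ij}^k\colon H_{ij}^k\to H_{ji}^k
$$
are linear maps, and $\bar F_{ijk}^l$, $\bar R_{ij}^k$ are linear maps in the
opposite directions. The group $G$ acts linearly on $W$. Let $Y\subset W$ be the
closed $G$-stable subset defined by $\bar F=F^{-1}$, $\bar R=R^{-1}$, the
pentagon equation and the two hexagon equations.

A point $z\in Y$ defines a braided monoidal category $\Sk_z$. It is the category
of finite-dimensional $I$-graded vector spaces, with tensor product
$X_i\otimes X_j=\bigoplus_kH_{ij}^k\otimes X_k$, associator $F$ and braiding $R$.
Tensoring with $X_0$ on either side is an equivalence, so no normalization of $F$
is needed for the unit axiom \cite[Definition 2.1.1]{EGNO}. The elements of $G$
taking $z$ to $z'$ are exactly the braided tensor structures on the identity
functor $\Sk_z\to\Sk_{z'}$.

Identifying $H_{ij}^k$ with $\Hom(X_k,X_i\otimes X_j)$, in $\B$ and in $\B'$, we
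get points $w,w'\in Y$ with $\Sk_w\simeq\B$ and $\Sk_{w'}\simeq\B'$. The
following lemma is essentially \cite[Lemma 3.3]{HT}. We give a proof for the
variety used here.

\begin{lemma}\label{l:closed}
The orbits $Gw$ and $Gw'$ are closed in $W$.
\end{lemma}

\begin{proof}
Let $z$ lie in the closure of $Gw$, so that $z\in Y$. We first check that $\Sk_z$
is rigid. Let $a_i$ be the block of $F_{ii^*i}^i$ with $m=n=0$, and $\bar a_i$ the
corresponding block of $\bar F$. These are maps between two lines in opposite
directions, so $\bar a_ia_i$ is a $G$-invariant polynomial. Up to a non-zero
factor, $a_i$ is the zigzag
$$
X_i\xrightarrow{\eta\otimes\id}(X_i\otimes X_{i^*})\otimes X_i\to
X_i\otimes(X_{i^*}\otimes X_i)\xrightarrow{\id\otimes e}X_i
$$
built from non-zero morphisms $\eta\colon\one\to X_i\otimes X_{i^*}$ and
$e\colon X_{i^*}\otimes X_i\to\one$. Similarly, $\bar a_i$ is the mirror zigzag.
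Both are non-zero at $w$, because $\B$ is rigid. Hence $a_i\ne0$ at $z$.

Rescale $e$ so that this zigzag in $\Sk_z$ is the identity. The other zigzag of
$\eta$ and $e$ is a scalar endomorphism $\kappa$ of $X_{i^*}$ with
$(\id\otimes\kappa)\eta=\eta$, so $\kappa=1$. Thus $X_{i^*}$ is a left dual of
$X_i$ and, exchanging $i$ and $i^*$, also a right dual. So $\Sk_z$ is a fusion
category.

The stabilizer $G_z$ consists of tensor structures on the identity functor of
$\Sk_z$. Two of them give isomorphic tensor functors if and only if they differ by
an element of the central torus
$$
T=\bigl\{(t_it_jt_k^{-1}\id_{H_{ij}^k})_{i,j,k}\ :\
t\in(\kk^\times)^I\bigr\}\subset G,
$$
which acts trivially on $W$. By Ocneanu rigidity, there are only finitely many
isomorphism classes of tensor functors between two fusion categories
(\cite{ENO1}, \cite[Section 9.1]{EGNO}). So $G_z/T$ is finite, and
$\dim Gz=\dim G-\dim T$ does not depend on $z$. Since the boundary of an orbit
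consists of orbits of smaller dimension, $z\in Gw$. The same argument applies to
$w'$.
\end{proof}

\subsection*{Invariant polynomials as links}

\begin{lemma}\label{l:invariants}
Every $G$-invariant polynomial on $W$ takes the same value at $w$ and at $w'$.
\end{lemma}

\begin{proof}
The space $W$ is a direct sum of blocks, each of which is a tensor product of
spaces $H_{ij}^k$ and their duals. By polarization and the first fundamental
theorem for general linear groups \cite[Chapter 9]{Pr}, the invariant polynomials
are spanned by \emph{complete contractions}. To form one, take a finite list of
blocks (repetitions allowed) and the tensor product of the corresponding
components of the point. Then contract along a perfect matching that pairs each
factor $H_{ij}^k$ with a factor $(H_{ij}^k)^*$. We fix such a contraction and
compute it at $w$.

Identify $(H_{ij}^k)^*$ with $\Hom(X_i\otimes X_j,X_k)$ by composition. The
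$(m,n)$ block of $F_{ijk}^l$ is the multilinear form
$$
d_l^{-1}\tr\bigl(\delta\circ(\id\otimes\gamma)\circ(\al\otimes\id)\circ\be\bigr),
$$
where $\al\in H_{ij}^m$, $\be\in H_{mk}^l$, $\gamma\in(H_{jk}^n)^*$ and
$\delta\in(H_{in}^l)^*$. The block $R_{ij}^k$ is the form
$d_k^{-1}\tr(\gamma\circ c_{X_i,X_j}\circ\al)$, where $\al\in H_{ij}^k$ and
$\gamma\in(H_{ji}^k)^*$. The blocks of $\bar F$ and $\bar R$ are given by the same
diagrams read in the opposite direction, with the inverse braiding. So, up to an
inverse dimension, every block is the value of a closed ribbon graph with
trivalent coupons colored by its arguments.

Let $\Ga$ be the split union of these graphs, one for each block in the list. Up
to a product of inverse dimensions, the contraction is the value of $\Ga$ in which
each matched pair of coupons is summed over dual bases $\ph_\al\in H_{ij}^k$,
$\ph^\al\in(H_{ij}^k)^*$.

We now eliminate the matched pairs one at a time. Join the two coupons of a pair
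by an arc that is otherwise disjoint from the graph. After an isotopy, a
neighborhood of the coupons and the arc is a ball in which the graph represents
the endomorphism $\hat\ph_\al\circ\hat\ph^\al$ of
$U=X_i\otimes X_j\otimes X_k^*$, where
$$
\hat\ph_\al=(\ph_\al\otimes\id)\coev_{X_k}\colon\one\to U,\qquad
\hat\ph^\al=\widetilde\ev_{X_k}(\ph^\al\otimes\id)\colon U\to\one .
$$
The $\hat\ph_\al$ form a basis of $\Hom(\one,U)$, and
$\hat\ph^\al\hat\ph_\be=d_k\delta_{\al\be}$. Hence
$$
\sum_\al\hat\ph_\al\circ\hat\ph^\al=d_k\,P_U .
$$
By Lemma~\ref{l:kill}, the sum over $\al$ can be replaced by $d_k\DD^{-2}$ times
three parallel strands encircled by an $\omega$-colored unknot. This replacement
respects the colors and orientations of the edges.

When all pairs are eliminated, we are left with a link whose components are
colored by simple objects or by $\omega$, times a monomial in the $d_i^{\pm1}$ and
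$\DD^{-2}$. The link, its coloring and the monomial depend only on the list of
blocks, the matching and the topological choices. So the same expression computes
the contraction at $w'$, and the two values agree by hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:links}]
The group $G$ is reductive, so invariant polynomials separate disjoint closed
orbits \cite[Section 1.2]{MFK}. By Lemmas~\ref{l:closed} and~\ref{l:invariants},
$Gw=Gw'$. Thus there is a braided equivalence $\B\to\B'$ inducing $\pi$. It is a
ribbon equivalence because $\theta_i=\theta'_i$ for all $i$.
\end{proof}

\section{Proof of the main theorems}\label{s:proof}

\subsection*{Proof of Theorem~\ref{t:RT}}
Clearly (1) implies (2), and (3) implies (1) by Lemma~\ref{l:twist}(2). Assume
(2). By Theorem~\ref{t:colors}, $\DD=\DD'$, and some sign twist $\B^\eps$ has the
same colored link invariants as $\B'$. By Theorem~\ref{t:links}, $\B^\eps$ and
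$\B'$ are ribbon equivalent. \qed

\subsection*{Proof of Theorem~\ref{t:TV}}
Part (1) follows from Theorems~\ref{t:TVRT} and~\ref{t:RT}. In part (2), the
implications (a)$\Rightarrow$(b)$\Rightarrow$(c) are clear. Put $\B=Z(\C)$.

Assume (c). By Theorems~\ref{t:TVRT} and~\ref{t:RT}, $Z(\C')\simeq\B^\eps$ for
some sign $\eps$. Then $q=1$ by Lemma~\ref{l:witt}, so $\B^\eps$ is braided
equivalent to $\B$ by Lemma~\ref{l:Phi}. The two centers are therefore braided
equivalent, which is (d).

Assume (d). Then $\dim\C=\dim\C'$, and we may identify $Z(\C')$ with $\B$ as a
braided category. It remains to account for the fact that its twist $\theta'$ may
differ from $\theta$. The ratio $\eps=\theta'\theta^{-1}$ is a tensor automorphism
of the identity functor, so $\eps_{i^*}=\eps_i^{-1}$. The ribbon condition gives
$\eps_{i^*}=\eps_i$. Hence $\eps$ is a sign, and $d'_i=\eps_id_i$.

Let $g$ be the invertible object corresponding to $\eps$. Tensoring with $g$
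permutes the simple objects and preserves $d_i^2$. So Theorem~\ref{t:TVRT} and
\eqref{e:g} give
$$
\dim\C'=\sum_i\eps_i\theta_id_i^2
=\theta_g^{-1}\sum_i\theta_{X_i\otimes g}\,d_i^2=\theta_g^{-1}\dim\C .
$$
Thus $\theta_g=1$ and $q=d_g=\pm1$, so Lemma~\ref{l:Phi} applies. By \eqref{e:g} we
have $\theta_{\Phi X_i}=\eps_i\theta_i$. Since $\Phi$ preserves parity,
$\theta'_{\Phi X_i}=\theta_i$. Hence $\Phi$ is a ribbon equivalence onto $Z(\C')$,
from $\B$ if $q=-1$ and from $\B^\eps$ if $q=1$. Now (a) follows from
Lemma~\ref{l:twist}(3) and Theorem~\ref{t:TVRT}. \qed

\section{Some examples}\label{s:examples}

We give one application and then test the hypotheses. Let $\Vect_G^\nu$ be the
category of vector spaces graded by a finite group $G$, with associator given by a
3-cocycle $\nu$ and with all simple objects of dimension $1$. Its state sum is the
Dijkgraaf--Witten invariant
\begin{equation}\label{e:DW}
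Z_{TV,\Vect_G^\nu}(M)=\frac1{|G|}\sum_{\rho\colon\pi_1M\to G}
\inv{\rho^*\nu,[M]} .
\end{equation}

\begin{example}
Let $G,H$ be finite groups of the same order. By Theorem~\ref{t:TV}, the equality
$|\Hom(\pi_1M,G)|=|\Hom(\pi_1M,H)|$ holds for all closed oriented 3-manifolds $M$
if and only if the Drinfeld doubles of $G$ and $H$ have braided equivalent
categories of representations.
\end{example}

\begin{example}
The sign twist cannot be omitted. Let $\TT=Z(\Vect_{\Z_2})$, and let $\eps$ be the
sign corresponding to $g=\psi$. Then $q=-1$, so by Lemma~\ref{l:witt} the category
$\TT^\eps$ is not a Drinfeld center. Nevertheless
$Z_{RT,\TT^\eps}=Z_{TV,\Vect_{\Z_2}}$. Thus even this theory has an extension to
the circle that differs from the one in \cite{BaK}.
\end{example}

\begin{example}\label{x:charp}
Characteristic zero is necessary. Let $\kk$ have characteristic $p$, and let $G$ be
a non-trivial group of order prime to $p$. For trivial $\nu$, the invariant
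\eqref{e:DW} lies in $\FF_p$, so it equals its own $p$-th power. Hence $\Vect_G$
and $\Vect_{G^p}$ have the same invariants, where $G^p$ is the direct product of
$p$ copies of $G$. They are not Morita equivalent, since their Frobenius--Perron
dimensions differ.
\end{example}

\begin{example}
Integral homology spheres are not enough. On each of them, both $\Vect_{\Z_4}$ and
$\Vect_{\Z_2^2}$ take the value $1/4$. The groups of invertible objects of their
centers are $\Z_4^2$ and $\Z_2^4$, so the categories are not Morita equivalent.
\end{example}

Finally, manifolds of unbounded genus are needed. In particular, no finite list of
manifolds works for all categories.

\begin{theorem}
For every $h\ge1$ there are two Morita inequivalent spherical fusion categories
whose Turaev--Viro invariants agree on all manifolds of Heegaard genus at most $h$.
\end{theorem}

\begin{proof}
Let $V=\FF_2^n$. Each trilinear form $t(x,y,z)=\sum_{a<b<c}t_{abc}x_ay_bz_c$ on $V$
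gives a 3-cocycle $\nu_t=(-1)^t$. Its value on the 3-torus spanned by the basis
vectors $e_a,e_b,e_c$ is $(-1)^{t_{abc}}$. So we obtain $2^{\binom n3}$ distinct
classes in $H^3(V,\kk^\times)$.

A fusion category Morita equivalent to $\Vect_V^\nu$ is determined, up to tensor
equivalence, by an indecomposable module category. By \cite{Os}, such a module
category is given by a subgroup $U\subset V$ and an element of a torsor over
$H^2(U,\kk^\times)$. There are at most $2^{n^2}$ choices for each. A tensor
equivalence class contains $\Vect_V^{\nu'}$ for at most $|GL(V)|\le2^{n^2}$
cohomology classes $\nu'$. Hence the categories $\Vect_V^{\nu_t}$ fall into at
least $2^{\binom n3-3n^2}$ Morita classes.

If $M$ has Heegaard genus at most $h$, we can embed $H_1(M;\FF_2)$ in $\FF_2^h$.
Every homomorphism $\pi_1M\to V$ then extends to a linear map
$\ell\colon\FF_2^h\to V$, in the same number of ways. So, for fixed $n$ and $M$,
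the sum \eqref{e:DW} depends on $t$ only through the function
$$
\tau\mapsto\#\{\ell:\ \ell^*t=\tau\}
$$
on the set of trilinear forms $\tau$ on $\FF_2^h$. There are at most
$(2^{hn}+1)^{2^{h^3}}$ such functions. The logarithm of this number grows linearly
in $n$. So for large $n$, two Morita inequivalent categories give the same
function.
\end{proof}

\end{document}
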